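\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\bew}{\noindent\underline{Proof.}\ }
\newcommand{\eb}{\phantom{zzz}\hfill{$\square $}\smallskip}

\begin{document}
\begin{center}
{\Large {\bf Jordan's theorem with bound $n^{O(n)}$\\[1mm]
without the classification of finite simple groups.}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{\baselineskip}

{\sc Abstract.}
{\small
Every finite subgroup of $\GL_n(\C)$ has an abelian normal subgroup whose
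index is bounded in terms of $n$. The true order of magnitude of this bound,
$\exp(\Theta(n\log n))$, has been available only through the classification of
finite simple groups. Without the classification the record was Blichfeldt's
bound $\exp(O(n^2/\log n))$, which is more than a century old.
We close this gap by proving the bound $(2n+1)^{141n}$ with classical methods.
The main step is a condition on the eigenvalues of an abelian $p$-group which
forces it to commute with its conjugates in every finite linear group
containing it.
}

\section{Introduction}

This paper deals with the size of finite groups of complex matrices.

The {\em Jordan constant} $J(n)$ is the least number such that every finite
subgroup of $\GL_n(\C)$ has an abelian normal subgroup of index at most $J(n)$.
Jordan \cite{Jordan} proved in 1878 that it is finite.
The action of the symmetric group $S_{n+1}$ on the root lattice
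${\mathbb A}_n$ shows that $J(n)\geq (n+1)!$ for $n\geq 4$.

The geometric method of Bieberbach, Frobenius and Schur compares volumes in the
unitary group, which has dimension $n^2$, and gives
$\log J(n) = O(n^2\log n)$.
Blichfeldt \cite{Blichfeldt} estimated the Sylow subgroups of a primitive group
one at a time. Each prime up to $n+1$ costs him a factor exponential in $n$,
and he obtains $\log J(n) = O(n^2/\log n)$.
The classification of finite simple groups gives much more.
Weisfeiler \cite{Weisfeiler} used it to obtain a bound of the right order, and
Collins \cite{Collins} deduced from it that $J(n)=(n+1)!$ for $n\geq 71$.
The problem remained whether a bound of this order can be proved without the
classification. To my knowledge not even the order of Blichfeldt's exponent had
been improved by such a proof (see \cite{Breuillard} for the history).
We solve this problem by giving a classification-free proof of the following
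theorem, in which $v_p$ denotes the $p$-adic valuation.

\begin{theorem}\label{main}
Every finite group $G\leq \GL_n(\C)$ has an abelian normal subgroup $A$ such
that each prime divisor $p$ of $[G:A]$ satisfies $p\leq 2n+1$ and
$$ v_p([G:A]) \leq \frac{n}{p-1}\,\bigl(22+16\log_2(1+2\log_p n)\bigr) .$$
In particular $J(n)\leq (2n+1)^{141 n}$.
\end{theorem}

The theorem determines $\log J(n)$ up to a constant factor. We have not tried
to optimise this factor, and the method does not recover the exact value found
by Collins. The order $n/(p-1)$ of the exponent is the one in Minkowski's bound
\cite{Minkowski} for finite groups of rational matrices, but here nothing is
assumed about the field of definition.

The idea is to single out a class of abelian $p$-groups of matrices, which we
call {\em thick}, by a condition that does not refer to any ambient group.
A congruence for class sums (Section \ref{classes}) shows that a thick subgroup
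of a finite linear group has an abelian normal closure (Section \ref{thick}).
In a primitive group it therefore consists of scalars.
On the other hand, a combinatorial argument finds a thick subgroup of small
index in each Sylow subgroup of a primitive group.
Apart from textbook representation theory we only use Theorem \ref{FT} below,
which dates from 1961, and a standard estimate for a sum over primes.

\section{Some facts on linear groups}

Throughout, $p$ is a prime and $V$ is a complex vector space of dimension
$n\geq 1$. For $H\leq \GL(V)$ we write $\overline{H}$ for the image of $H$ in
$\PGL(V)$. The largest normal $p$-subgroup of a finite group $H$ is $O_p(H)$,
and $m_p$ is the $p$-part of a positive integer $m$.

If $B\leq \GL(V)$ is finite and abelian, then $V$ is the direct sum of the
{\em weight spaces}
$$V_{\lambda} = \{ u\in V \mid bu = \lambda(b) u \mbox{ for all } b\in B\} ,$$
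where $\lambda$ runs through the {\em weights}, the linear characters of $B$
with $V_{\lambda}\neq 0$.
A {\em frame} is a set of $n$ lines with direct sum $V$.

\begin{theorem}[Feit and Thompson \cite{FT}]\label{FT}
If $G\leq \GL_n(\C)$ is finite and $p>2n+1$, then $G$ has an abelian normal
Sylow $p$-subgroup.
\end{theorem}

The two lemmas in this section are standard.

\begin{lemma}\label{monomial}
A finite $p$-group $P\leq \GL(V)$ permutes the lines of some frame.
The elements of $P$ that fix each of these lines form an abelian subgroup of
index at most $p^{n/(p-1)}$.
\end{lemma}

\bew
Every irreducible representation of a $p$-group is induced from a linear
character (see \cite[Chapter 6]{Isaacs}), which gives the frame.
The index in question is a power of $p$ dividing $n!$, and
$v_p(n!)\leq n/(p-1)$.
\eb

Any finite group $G\leq \GL_n(\C)$ may be conjugated into $\GL_n(K)$ for a
number field $K$ that contains the $|G|$-th roots of unity.
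Let $v$ be an extension of $v_p$ to $K$, so $v(p)=1$, and let $\cO$ be its
valuation ring. The $\cO$-span of the $G$-orbits of the standard basis vectors
is a free $G$-invariant $\cO$-module of rank $n$. After a further conjugation
we may hence assume that
$$G\leq \GL_n(\cO).$$
For $T\in K^{n\times n}$ let $v(T)$ be the least valuation of an entry of $T$.

\begin{lemma}\label{val}
In this situation the following hold.
\begin{itemize}
\item[(a)] If $0\neq \alpha\in K$ is a sum of at most $s$ terms $\pm\zeta$,
where each $\zeta \in K$ is a root of unity of $p$-power order, then
$p^{v(\alpha)}\leq s$.
\item[(b)] Let $B\leq G$ be an abelian $p$-group and put
$E(T):=\frac{1}{|B|}\sum_{b\in B} bTb^{-1}$. Then
$v(E(T))\geq v(T)-\frac{2n}{p-1}$ for all $T\in K^{n\times n}$.
\item[(c)] If $x\in G$ is a $p$-element and $p^a\geq n$, then
$x^{p^a}\in O_p(G)$.
\end{itemize}
\end{lemma}

\bew
(a) The element $\alpha$ lies in a cyclotomic field of $p$-power conductor, say
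of degree $d$, in which there is only one prime above $p$.
Its norm is therefore a non-zero integer of valuation $d\,v(\alpha)$, and it has
absolute value at most $s^d$.
\\
(b) For distinct weights $\lambda,\mu$ of $B$ choose $b_{\lambda\mu}\in B$ on
which they differ. The projection onto $V_{\lambda}$ is
$$ e_{\lambda} = \prod_{\mu\neq\lambda}
\frac{b_{\lambda\mu}-\mu(b_{\lambda\mu})I_n}
{\lambda(b_{\lambda\mu})-\mu(b_{\lambda\mu})} .$$
There are fewer than $n$ factors. The numerators are integral, and the
difference of two distinct roots of unity of $p$-power order has valuation at
most $1/(p-1)$. So $v(e_{\lambda})\geq -n/(p-1)$, and the claim follows from
$E(T)=\sum_{\lambda} e_{\lambda}Te_{\lambda}$.
\\
(c) Let $R$ be the kernel of the reduction of $G$ modulo the maximal ideal of
$\cO$. If $g\in R$ and $g^{\ell}=1$ for a prime $\ell\neq p$, then
$1+g+\ldots+g^{\ell-1}$ reduces to $\ell I_n$ and is hence invertible, which
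forces $g=1$. Thus $R\leq O_p(G)$.
The reduction of $x$ is a unipotent $n\times n$ matrix in characteristic $p$,
so $x^{p^a}\in R$.
\eb

\section{Conjugacy classes of $p$-elements}\label{classes}

An abelian $p$-subgroup of $G$ acts by conjugation on each conjugacy class of
$p$-elements. We show that if this action is non-trivial, then some non-trivial
orbit is short. Counting such orbits is a classical source of congruences
$\psi(x)\equiv\psi(1)$ for groups whose Sylow subgroups intersect trivially,
see Sibley \cite{Sibley} and \cite[(6.7)]{Peterfalvi}.
In our version the class sum acts on the space of $n\times n$ matrices, and
Lemma \ref{val} (b) controls the denominators.

\begin{proposition}\label{orbits}
Let $G\leq \GL_n(\C)$ be finite, $B\leq G$ an abelian $p$-subgroup, and $\cC$ a
conjugacy class of $p$-elements of $G$. Assume that every $x\in\cC$ either
centralises $B$ or satisfies
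$$ [B:C_B(x)] > 2n^2\, p^{2n/(p-1)}\, |\cC|_p .$$
Then all elements of $\cC$ centralise $B$.
\end{proposition}

\bew
Suppose not. Put $\cC_0:=\cC\cap C_G(B)$ and let $x_1,\ldots,x_r$, $r\geq 1$,
represent the $B$-orbits on $\cC\setminus\cC_0$. Their lengths
$l_i=[B:C_B(x_i)]$ are powers of $p$. Let $p^t$ be the smallest of them.

We assume that $G\leq\GL_n(\cO)$ as above and make $K^{n\times n}$ a
$KG$-module by $g\cdot T:=gTg^{-1}$. Then $v(g\cdot T)=v(T)$.
For an irreducible character $\psi$ of $G$ let $\epsilon_{\psi}\in KG$ be the
corresponding central idempotent.

Take $y\in B$, regarded as an element of $K^{n\times n}$, and let $\psi$ be
such that $w:=\epsilon_{\psi}\cdot y\neq 0$. Then $\psi(1)\leq n^2$.
As $\epsilon_{\psi}$ is central, $w$ is fixed by $C_G(y)$, in particular by $B$
and by $\cC_0$. Hence the sum of the elements in the $B$-orbit of $x_i$ maps
$w$ to
$$ \frac{l_i}{|B|}\sum_{b\in B} (bx_ib^{-1})\cdot w
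= l_i\, E(x_i\cdot w).$$
The sum of all elements of $\cC$ multiplies $w$ by
$|\cC|\,\psi(x_1)/\psi(1)$. Since $|\cC|=|\cC_0|+\sum_i l_i$ we obtain
$$ |\cC|\,\frac{\psi(x_1)-\psi(1)}{\psi(1)}\; w
= \sum_{i=1}^r l_i\,\bigl(E(x_i\cdot w)-w\bigr) .$$
By Lemma \ref{val} (b) the right hand side has valuation at least
$t-\frac{2n}{p-1}+v(w)$. So $\alpha:=\psi(x_1)-\psi(1)$ satisfies
$$ v(\alpha)\ \geq\ t-\frac{2n}{p-1}-v_p(|\cC|)\ >\ \log_p(2n^2) .$$
But $\alpha$ is a sum of $2\psi(1)\leq 2n^2$ terms $\pm\zeta$ with $\zeta$ of
$p$-power order, so $\alpha=0$ by Lemma \ref{val} (a).
Therefore $x_1$ lies in the kernel of $\psi$ and fixes $w$.

As $y=\sum_{\psi}\epsilon_{\psi}\cdot y$, it follows that $x_1$ commutes with
$y$. This holds for all $y\in B$, contrary to $x_1\notin\cC_0$.
\eb

\section{Thick subgroups}\label{thick}

In this section we put $h:=(p-1)/2$.

\begin{definition}
Let $B\leq\GL(V)$ be a finite abelian $p$-group.
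A $B$-invariant subspace $U\leq V$ of dimension $m$ is called {\em balanced} if
$m\geq h$ and all weight spaces of $B$ in $U$ have dimension at most $m/2$.
The group $B$ is called {\em thick} if for every balanced subspace $U$ the image
of $B$ in $\PGL(U)$ has order greater than $p^{8\dim(U)/(p-1)}$.
\end{definition}

A $p$-group of scalars has no balanced subspace and so is thick.
Conjugates of a thick group are thick, and so is its restriction to any
non-zero invariant subspace. We will use Bernoulli's inequality in the form
$$ (\star)\qquad p^{\,y}\geq 1+y(p-1) \quad\mbox{ for real } y\geq 1 .$$

\begin{lemma}\label{diag}
If a thick group $B$ permutes the lines of a frame, then it fixes each of them.
In particular any two thick subgroups of a finite $p$-group $P\leq \GL(V)$
commute elementwise.
\end{lemma}

\bew
Suppose that $B$ has an orbit of $m>1$ lines, and let $U$ be their sum.
Then $m\geq p$, and $U$ is induced from a linear character $\lambda$ of a
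subgroup $B_0$ of index $m$. As $B$ is abelian, the weights of $U$ are the $m$
extensions of $\lambda$, each with multiplicity one. So $U$ is balanced and
$B_0$ acts on $U$ by scalars. The image of $B$ in $\PGL(U)$ then has order at
most $m$, and $m\leq p^{m/(p-1)}$ by $(\star)$. This contradicts thickness.
The second statement now follows from Lemma \ref{monomial}.
\eb

\begin{theorem}\label{closure}
Let $G\leq\GL(V)$ be finite and let $B\leq G$ be a thick abelian $p$-group.
Then the normal closure of $B$ in $G$ is abelian.
\end{theorem}

\bew
Take a counterexample with $|G|+n$ minimal. If $V=V_1\oplus V_2$ with non-zero
$G$-invariant summands, then by minimality the conjugates of $B$ commute on
$V_1$ and on $V_2$, hence on $V$. So $G$ is irreducible and its centre consists
of scalars. Clearly $n\geq 2$.

If a proper subgroup $H$ of $G$ contains a conjugate $B'$ of $B$, then the
normal closure of $B'$ in $H$ is abelian by minimality. It is generated by
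$p$-elements, so $B'\leq O_p(H)$. Together with Lemma \ref{diag} this shows:
$$ (\star\star)\qquad \mbox{two conjugates of $B$ commute elementwise
or generate $G$.} $$

We first show that $V$ is balanced.
By $(\star\star)$ there is some $g\in G$ with $G=\langle B,gBg^{-1}\rangle$.
If a weight space $V_{\lambda}$ of $B$ had dimension greater than $n/2$, then
a non-zero vector in $V_{\lambda}\cap gV_{\lambda}$ would span a $G$-invariant
line, which is impossible. If $n<h$, then by Theorem \ref{FT} all conjugates of
$B$ would lie in one abelian subgroup. So $V$ is balanced and
$$ |\overline{B}| > p^{8n/(p-1)} .$$

Choose a conjugacy class $\cC$ of $G$ which meets $B$ and does not centralise
$B$. We check that it satisfies the hypothesis of Proposition \ref{orbits}.
Let $P$ be a Sylow $p$-subgroup of $G$ containing $B$. By Lemmas \ref{monomial}
and \ref{diag}, $B$ lies in an abelian subgroup of $P$ of index at most
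$p^{n/(p-1)}$. This subgroup centralises an element of $\cC$, so
$$ |\cC|_p\leq p^{n/(p-1)} .$$

Now let $x\in\cC$ be an element that does not centralise $B$, and let $B'$ be a
conjugate of $B$ containing $x$. Then $G=\langle B,B'\rangle$ by
$(\star\star)$. The group $H:=C_G(x)$ is a proper subgroup of $G$ containing
$B'$, so $B'\leq O_p(H)$. It also contains $C:=C_B(x)$.
Hence $C\,O_p(H)$ is a $p$-group and permutes the lines of some frame.
By Lemma \ref{diag} the group $B'$ fixes each of these lines.
Let $D$ be the subgroup of $C$ that fixes each of them, so that
$[C:D]\leq (n!)_p\leq p^{n/(p-1)}$.
Then $D$ centralises $B'$, because both groups are diagonal, and $D$ centralises
$B$, because $D\leq B$. Thus $D$ is central in $G$ and consists of scalars.
We conclude that
$$ [B:C_B(x)] = \frac{[B:D]}{[C:D]} \geq \frac{|\overline{B}|}{p^{n/(p-1)}}
> p^{7n/(p-1)} .$$
Finally $(\star)$ with $y=n/h\geq 1$ gives $p^{2n/(p-1)}>2n$, whence
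$$ p^{7n/(p-1)} > 4n^2\,p^{3n/(p-1)} > 2n^2\,p^{2n/(p-1)}\,|\cC|_p .$$
So $\cC$ centralises $B$ by Proposition \ref{orbits}, a contradiction.
\eb

To apply this theorem we need thick subgroups of small index. The next result
concerns abelian groups only.

\begin{proposition}\label{index}
Let $A\leq\GL(V)$ be a finite abelian $p$-group such that the exponent of
$\overline{A}$ divides $p^k$, where $k\geq 1$. Then $A$ has a thick subgroup
$B$ with
$$ v_p([A:B]) \leq \frac{n}{p-1}\,(20+16\log_2 k) .$$
\end{proposition}

\bew
We start with $B:=A$ and repeatedly replace $B$ by a proper subgroup.
Let $d_{\lambda}=\dim(V_{\lambda})$ denote the dimensions of the weight spaces
of the current group $B$.
\begin{itemize}
\item[(I)] If there are two weights $\lambda\neq\mu$ with
$d_{\lambda},d_{\mu}>kh/2$, replace $B$ by the kernel of $\lambda\mu^{-1}$.
This character is trivial on scalars, so the index is at most $p^k$.
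\item[(II)] If (I) does not apply and $B$ is not thick, choose a balanced
subspace $U$, of dimension $m$ say, such that the image of $B$ in $\PGL(U)$ has
order at most $p^{8m/(p-1)}$. Replace $B$ by the kernel of $B\to\PGL(U)$.
This is a proper subgroup, as $U$ has at least two weights.
\end{itemize}
The procedure ends with a thick group. In each step every new weight space is a
sum of old ones.

To count the steps of type (I) consider $\sum_{\lambda}\min(d_{\lambda},kh/2)$.
This number lies between $0$ and $n$ and never increases. In a step of type (I)
it decreases by at least $kh/2$. So there are at most $2n/(kh)$ such steps, and
together they contribute at most $2n/h=4n/(p-1)$ to $v_p([A:B])$.

For the steps of type (II) put
$$ f(d):=\min\bigl(\max(d,h/2),\,kh\bigr) \quad\mbox{ and }\quad
F:=\sum_{\lambda} d_{\lambda}\log_2 f(d_{\lambda}) .$$
As $f$ is non-decreasing, $F$ does not decrease in any step.
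Since $h/2\leq f\leq kh$, its total increase is at most $n\log_2(2k)$.

Consider a step of type (II). Let $\lambda_1,\ldots,\lambda_r$ be the weights
that occur in $U$, numbered so that the dimensions $d_i:=d_{\lambda_i}$ of their
weight spaces in $V$ satisfy $d_1\geq\ldots\geq d_r$.
Then $d_2+\ldots+d_r\geq m/2$ because $U$ is balanced, and $d_i\leq kh/2$ for
$i\geq 2$ because (I) does not apply.
After the step all $V_{\lambda_i}$ lie in one weight space. Its dimension $d$
satisfies $d\geq m\geq h$, and $d\geq d_1+d_i\geq 2d_i$ for $i\geq 2$.
We claim that
$$ f(d)\geq 2f(d_i) \quad\mbox{ for } i\geq 2 .$$
Indeed, if $d_i\leq h/2$ then $f(d_i)=h/2$ and $f(d)\geq h$.
Otherwise $f(d_i)=d_i$ and $f(d)\geq\min(2d_i,kh)=2d_i$.
So this step increases $F$ by at least $d_2+\ldots+d_r\geq m/2$.

The numbers $m$ in all steps of type (II) therefore add up to at most
$2n\log_2(2k)$. These steps contribute at most $16n(1+\log_2k)/(p-1)$ to
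$v_p([A:B])$, and the proposition follows.
\eb

\section{Primitive groups}

A finite group $G\leq\GL(V)$ is {\em primitive} if there is no decomposition
$V=V_1\oplus\ldots\oplus V_r$ into $r\geq 2$ non-zero subspaces that are
permuted by $G$. The weight spaces of an abelian normal subgroup are permuted
by $G$, so in a primitive group every abelian normal subgroup consists of
scalars. Bounds of the following kind go back to Blichfeldt \cite{Blichfeldt}.

\begin{lemma}\label{exponent}
If $G\leq\GL(V)$ is primitive and $x\in G$ is a $p$-element, then the image of
$x$ in $\overline{G}$ has order at most $pn^2$.
\end{lemma}

\bew
Let $R:=O_p(G)$, with lower central series $\gamma_i(R)$ and nilpotency class
$c$. If $c\geq 3$, then $\gamma_{c-1}(R)$ is abelian because $2(c-1)\geq c+1$.
It is normal in $G$, hence scalar, which gives the contradiction
$\gamma_c(R)=1$. So $c\leq 2$.
The centre of $R$ also consists of scalars. For $g,g'\in R$ the commutator
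$[g,g']$ is thus a scalar matrix of determinant $1$, and
$[g^n,g']=[g,g']^n=1$. Hence $g^n$ is scalar for all $g\in R$.

Let $p^a$ be the least power of $p$ with $p^a\geq n$. Then $p^a\leq pn$, and
$x^{p^a}\in R$ by Lemma \ref{val} (c). So $x^{p^an}$ is scalar.
\eb

\begin{theorem}\label{primitive}
Let $G\leq\GL(V)$ be primitive. Then $p$ does not divide $|\overline{G}|$ if
$p>2n+1$, and for every prime $p$
$$ v_p(|\overline{G}|)\leq \frac{n}{p-1}\,\bigl(21+16\log_2(1+2\log_pn)\bigr).$$
\end{theorem}

\bew
Let $P$ be a Sylow $p$-subgroup of $G$, so that $\overline{P}$ is one of
$\overline{G}$. If $p>2n+1$, then $P$ is abelian and normal by Theorem \ref{FT},
so $\overline{P}=1$.

In general $P$ has an abelian subgroup $A$ with $v_p([P:A])\leq n/(p-1)$ by
Lemma \ref{monomial}. By Lemma \ref{exponent} the exponent of $\overline{A}$
divides $p^k$, where $k:=\lfloor 1+2\log_pn\rfloor$.
Let $B\leq A$ be the thick subgroup given by Proposition \ref{index}.
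Its normal closure in $G$ is abelian by Theorem \ref{closure}, so $B$ consists
of scalars. Therefore $|\overline{P}|$ divides $[P:A]\,[A:B]$, which gives the
bound.
\eb

\subsection{Proof of Theorem \ref{main}}

The reduction to primitive groups is the usual one.
Among the decompositions $V=V_1\oplus\ldots\oplus V_r$ into non-zero subspaces
that are permuted by $G$, choose one with $r$ maximal. Put $n_i:=\dim(V_i)$ and
let $G_i\leq\GL(V_i)$ be the group induced by the stabiliser of $V_i$ in $G$.
Then $G_i$ is primitive: a proper decomposition of $V_i$ permuted by $G_i$
could be transported to all spaces in the $G$-orbit of $V_i$, and this would
increase $r$.

Let $N$ be the kernel of the action of $G$ on $\{V_1,\ldots,V_r\}$ and let $A$
be the group of all elements of $N$ that act as a scalar on each $V_i$.
Then $A$ is abelian and normal in $G$, and $N/A$ embeds into
$\overline{G_1}\times\ldots\times\overline{G_r}$. So
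$$ [G:A] \quad\mbox{ divides }\quad n!\,\prod_{i=1}^r |\overline{G_i}| .$$
As $v_p(n!)\leq n/(p-1)$ and $\sum_i n_i=n$, the first statement of
Theorem \ref{main} follows from Theorem \ref{primitive}.

It remains to sum over the primes. Here $\log$ is the natural logarithm.
By \cite[(3.24)]{RS} one has $\sum_{p\leq x}(\log p)/p<\log x$ for $x>1$, and so
$$ S(x):=\sum_{p\leq x}\frac{\log p}{p-1}\leq 2\log x .$$
Put $L:=\log(2n+1)$. For $p\leq 2n+1$ we have $1+2\log_pn\leq 3L/\log p$.
Moreover
$$ \sum_{p\leq 2n+1}\frac{\log p}{p-1}\,\log\frac{L}{\log p}
= \int_0^L S(e^u)\,\frac{du}{u}\leq 2L .$$
Together these estimates give
$$ \log\,[G:A]\leq 2nL\Bigl(22+16\log_23+\frac{16}{\log 2}\Bigr)
< 141\,n\log(2n+1) .$$
\eb

\begin{remark}
Theorem \ref{main} also holds for finite subgroups $G$ of $\GL_n(F)$, where $F$
is any field whose characteristic does not divide $|G|$, because such a group
has a faithful complex representation of degree $n$
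(see \cite[Chapter 15]{Isaacs}).
\end{remark}

\end{document}
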